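\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{highcor}{Corollary~\ref{cor:high}}
\newtheorem*{stringcor}{Corollary~\ref{cor:string}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Link Concordance and Boundary Link Concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Seifert form of a slice boundary link is metabolic, in every odd dimension. It follows that a boundary link in $S^{2q+1}$, $q\geq 2$, is slice if and only if it is boundary slice. This answers a long-standing question and solves the slicing problem for these links. For classical links it shows that the whole algebraic boundary link concordance group, torsion included, obstructs topological sliceness. The obstruction also applies to homology boundary links. Our main tool is that a generic matrix representation of the free group extends over any slice disk exterior after a field extension of odd degree.
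\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We give a new method for showing that links are not slice. As an application we prove that the Seifert form of a boundary link obstructs all slice disks, and not only those that are compatible with its Seifert surfaces.

A \emph{link} $L$ of $m$ components is an ordered collection of $m$ disjoint, smooth, oriented $(2q-1)$-spheres in $S^{2q+1}$, where $q\geq 1$. It is \emph{slice} if its components bound disjoint locally flat disks in $B^{2q+2}$. It is a \emph{boundary link} if its components bound disjoint connected Seifert surfaces $\Sigma_1,\dots,\Sigma_m$. It is \emph{boundary slice} if surfaces and disks can be chosen so that the $m$ closed manifolds they form bound disjoint oriented $(2q+1)$-manifolds in the ball. The \emph{Seifert form} is the pairing $\operatorname{lk}(x^+,x')$ on $\bigoplus_i H_q(\Sigma_i)/\text{torsion}$. It is \emph{metabolic} if it vanishes on a subgroup $\bigoplus_i U_i$, where each $U_i$ is a half-rank summand of $H_q(\Sigma_i)/\text{torsion}$.

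Levine showed that a slice knot has a metabolic Seifert form, and that the converse holds for $q\geq2$ \cite{L1}. Cappell and Shaneson classified high-dimensional boundary links up to boundary concordance \cite{CS}. Ko and Mio expressed that classification in terms of the \emph{algebraic boundary link concordance group} $G(m,(-1)^q)$ of Seifert forms modulo metabolic ones \cite{Ko,Mi}. A boundary slice link has a metabolic Seifert form, and for $q\geq 2$ a boundary link with a metabolic Seifert form is boundary slice. Sheiham found a complete set of invariants for this group \cite{Sh}. He showed that for $m\geq 2$ it is isomorphic to
$$
\Z^\infty\oplus\Z_2^\infty\oplus\Z_4^\infty\oplus\Z_8^\infty .
$$

None of this determines which boundary links are slice. The invariants come from the map of the link group onto the free group $F$ defined by the Seifert surfaces, and that map need not extend over the exterior of a given set of slice disks. So the following question remained (see \cite{Sh,Fr,L3}): \emph{is a slice boundary link boundary slice?} The companion question, whether every high-dimensional link is concordant to a boundary link, was answered negatively by Cochran and Orr \cite{CO1}.

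Parts of the group have been shown to obstruct ordinary concordance. The closest earlier result is due to Levine, who proved this for the signatures associated to unitary representations of $F$ \cite{L3} (see also \cite{L2,Fr}). Signatures vanish on elements of finite order. Some elements of finite order are detected by Cha's invariants from towers of $p$-covers \cite{Cha}. For the Bing double of a knot $K$, Cimasoni showed that $K$ is algebraically slice if the double is boundary slice \cite{Ci}. Cha, Livingston and Ruberman reached the same conclusion when it is merely slice \cite{CLR}. Cochran, Harvey and Leidy then exhibited classical boundary links that are trivial in $G(m,-1)$ but are not slice \cite{CHL}. For recent work with abelian coefficients see \cite{CCS}.

We prove:

\begin{mainthm}
Let $L\subset S^{2q+1}$, $q\geq 1$, be a boundary link, or more generally a homology boundary link. If $L$ is slice then every Seifert form for $L$ is metabolic.
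\end{mainthm}

\begin{highcor}
For a boundary link $L\subset S^{2q+1}$, $q\geq 2$, the following are equivalent: $L$ is slice; $L$ is boundary slice; the Seifert form of $L$ is metabolic.
\end{highcor}

Thus Sheiham's invariants are a complete set of slicing obstructions for these links. In the classical dimension we obtain the analogue for links of Levine's epimorphism. Let $\B(m)$ be the group of boundary string links of $m$ components, modulo ordinary topological concordance.

\begin{stringcor}
The Seifert form defines an epimorphism $\B(m)\to G(m,-1)$.
\end{stringcor}

\noindent\textbf{Remark}: For $q=1$ the converse of Theorem~\ref{thm:main} is false, for example by \cite{CHL}. We do not decide whether a slice classical boundary link must be boundary slice, nor whether a knot with slice Bing double must be slice.

\smallskip
The obstructions of \cite{CHL} use solvable coefficient systems. Ours are generic representations of $F$ in central simple algebras. A Seifert form assigns a Witt class to each such representation (Section~\ref{sec:witt}). We show in Section~\ref{sec:odd} that the representation extends over the exterior of the slice disks after a field extension of \emph{odd} degree, and such an extension loses no Witt class. It follows that the Witt classes of a slice link do not change when the representation is multiplied by a character, and that the same holds in every tower of double covers (Section~\ref{sec:slice}). The rest is linear algebra. In Section~\ref{sec:pencils} we turn this invariance into an identity of determinants. In Section~\ref{sec:covers} we use the identity to split the Seifert form into smaller pieces in a cyclic cover, and we finish by induction.

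\section{Twisted Witt Classes and How to Compute Them}\label{sec:witt}

In this section we define the Witt classes associated to a Seifert form and identify them with twisted intersection forms.

Let $T$ be obtained from $B^{2q+2}$ by attaching $2q$-handles along $L$, with zero framings if $q=1$, and let $M=\partial T$. Thus $T$ is homotopy equivalent to a wedge of $m$ spheres of dimension $2q$. A \emph{Seifert system} for $L$ is a collection $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_m$ of disjoint closed connected oriented hypersurfaces in $M$ whose classes form a basis of $H_{2q}(M;\Z)$. The capped-off Seifert surfaces of a boundary link are an example. The links that have a Seifert system are the \emph{homology boundary links} (compare \cite{CO2}).

Every $q$-cycle $x$ on $\Sigma$ is null-homologous in $M$. For $q=1$ this is because its push-offs $x^\pm$ miss $\Sigma$. Hence the Seifert pairings $A^\pm(x,x')=\operatorname{lk}(x^\pm,x')$ are defined. They are intersection numbers of bounding chains in $T$, and for a boundary link they are the usual ones. The difference $\lambda=A^--A^+$ is, up to sign, the intersection form of $\Sigma$, so it is unimodular. Define an operator $a$ on $H_q(\Sigma;\Q)$ by
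$$
\lambda(x,ax')=A^+(x,x')+A^-(x,x').
$$
This gives an instance of the following notion, as in \cite{Sh}.

\begin{defn}
A \textbf{rational Seifert form} is a finite-dimensional $\Q$-vector space $V$ with a nonsingular $(-1)^q$-symmetric form $\lambda$, an orthogonal decomposition $V=V_1\perp\dots\perp V_m$ with projections $p_i$, and a skew-adjoint operator $a$. A subspace is \textbf{invariant} if it is preserved by $a$ and by all the $p_i$.
\end{defn}

If $V$ has an invariant subspace $U$ with $U=U^\perp$, then $A^+$ is metabolic: intersect $U$ with the integral lattice.

We use the following standard facts for any space with a nonsingular $\pm$hermitian form and an algebra $\B$ of operators closed under adjoints. A subspace is \emph{isotropic} if the form vanishes on it. The space is \emph{anisotropic} if it has no non-zero invariant isotropic subspace. If $U$ is a maximal invariant isotropic subspace then $U^\perp/U$ is anisotropic, and we call it an \emph{anisotropic part}. In an anisotropic space every invariant subspace has an invariant orthogonal complement, so $\B$ is semisimple. Moreover each simple factor of $\B$ is closed under adjoints, since otherwise the corresponding isotypic summand would be isotropic.

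A \emph{coefficient algebra} is a central simple algebra $\E$ over a field of characteristic zero, with an involution that is non-trivial on the center. We write $\kappa$ for the fixed field of the center. A \emph{coefficient module} is a finitely generated free right $\E$-module $E$ with a nonsingular hermitian form $h$. Its unitary group $U(E)$ is the group of $\kappa$-points of an algebraic group $\U$ that becomes a general linear group over $\overline\kappa$. We write $[f]$ for the Witt class of a nonsingular $\pm$hermitian form $f$ over $\E$. It is zero exactly when $f$ is metabolic, that is, has an isotropic submodule of half the dimension.

\begin{prop}\label{prop:witt}
Let $\E$ be a coefficient algebra.
\begin{enumerate}
\item If $U$ is an isotropic submodule for $f$, then $f$ and the form on $U^\perp/U$ have the same Witt class. If a diagonal block of $f$ is nonsingular, then $f$ is the orthogonal sum of that block and its Schur complement.
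\item (Bayer-Fluckiger--Lenstra \cite{BL}) If $\kappa'/\kappa$ has odd degree, then the Witt groups of $\E$ inject into those of $\E\otimes_\kappa\kappa'$.
\item Let $f$ be a $\pm$hermitian matrix over $\E\otimes_\kappa\kappa(s_1,\dots,s_l)$ that is regular and invertible at a point $c\in\kappa^l$. If $[f]=0$ then $[f(c)]=0$.
\item Let $X$ be a closed oriented topological manifold of even dimension, with a local system of nonsingular hermitian free $\E[t^{\pm1}]$-modules of finite rank, where $\bar t=t^{-1}$. Then the Witt class of its intersection form over $\E(t)$ is the image of the Witt class of the intersection form over $\E$ obtained by setting $t=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is elementary. For (3), specialize one variable at a time. Intersect a half-dimensional isotropic submodule with the standard lattice over the discrete valuation ring, and reduce.

For (4), recall that $X$ has a symmetric signature in the even-dimensional $L$-group of $\E[t^{\pm1}]$. It is natural in the ring, and over a semisimple ring it gives the Witt class of the intersection form \cite{R3}. Since $2$ is invertible, symmetric and quadratic $L$-groups agree. By \cite{R1},
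$$
L^h_{n}(\E[t^{\pm1}])\cong L^h_{n}(\E)\oplus L^p_{n-1}(\E),
$$
and the odd-dimensional projective $L$-groups of a semisimple ring vanish \cite{R2}. So the symmetric signature is extended from $\E$.
\end{proof}

Let $F$ be the free group on $x_1,\dots,x_m$. Let $u\colon F\to U(E)$ be a representation, and put $u_i=u(x_i)$. If every $1-u_i$ is invertible, then the operators
$$
y_i=(1+u_i)(1-u_i)^{-1}
$$
are skew-adjoint. In that case, for a rational Seifert form $V$, we define $H_V(u)$ to be the $(-1)^{q+1}$-hermitian form on $V\otimes E$ that is represented, with respect to $\lambda\otimes h$, by the operator
\begin{equation}\label{eq:H}
a\otimes 1+\sum_i p_i\otimes y_i .
\end{equation}
If $U\subset V$ is invariant and isotropic and $H_V(u)$ is nonsingular, then $[H_V(u)]=[H_{U^\perp/U}(u)]$ by Proposition~\ref{prop:witt}(1).

Now push $\Sigma$ into the interior of $T$ and let $N$ be its exterior. Cutting $N$ along the $m$ walls traced out by this push gives a copy of $T$. So, up to homotopy, $N$ is obtained from $T$ by joining $\Sigma_i^+$ to $\Sigma_i^-$ with a cylinder, for each $i$. In particular $\pi_1(N)=F$, with $x_i$ dual to the $i^{th}$ wall. The next calculation is the familiar one for pushed-in Seifert surfaces (compare \cite{Fr}).

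\begin{lem}\label{lem:calc}
Let $V=H_q(\Sigma;\Q)$. If every $1-u_i$ is invertible, then the intersection form on $H_{q+1}(N;E)$ is $\pm\frac12H_V(u)$, with a sign that does not depend on $u$.
\end{lem}

\begin{proof}
Consider the Mayer--Vietoris sequence
$$
H_{q+1}(\Sigma)\otimes E\to H_{q+1}(T)\otimes E\to H_{q+1}(N;E)\to V\otimes E\to 0 .
$$
The first map is onto: its target is zero if $q>1$, and it is $\bigoplus(1-u_i)$ if $q=1$. Thus $H_{q+1}(N;E)\cong V\otimes E$. For a cycle $x$ on $\Sigma_i$, the class corresponding to $x\otimes e$ is $c^+\otimes e-c^-\otimes u_ie$, where $c^\pm$ is a chain in $T$ bounded by $x^\pm$.

Represent a second class $x'\otimes e'$, with $x'$ on $\Sigma_j$, at a greater depth in the wall. After cutting, the two copies of $x'$ are closer to $\Sigma$ than those of $x$. So the intersection number is, up to a universal sign,
$$
A^+(x,x')\,h(e,(1-u_j)e')-A^-(x,x')\,h(u_ie,(1-u_j)e').
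$$
Put $f=(1-u_i)e$ and $f'=(1-u_j)e'$. Then $e=\frac12(y_i+1)f$ and $u_ie=\frac12(y_i-1)f$. The expression becomes $\frac12\lambda(x,ax')h(f,f')+\frac12\lambda(x,x')h(f,y_if')$.
\end{proof}

\section{Extending Representations over Fields of Odd Degree}\label{sec:odd}

Gerstenhaber and Rothaus used the degree of a word map to extend unitary representations over a group obtained by adjoining equally many generators and homologically independent relations \cite{GR}. The group of a slice disk exterior need not have such a presentation. The following result takes the place of theirs. It concerns a single component of the representation variety.

\begin{thm}\label{thm:odd}
Let $G\to\Pi$ be a homomorphism from a free group of rank $n$ to a finitely generated group. Suppose that $H_1(G;\Z)\to H_1(\Pi;\Z)$ is injective with finite cokernel of odd order, and that $H_2(\Pi;\Q)=0$. Let $\U$ be an algebraic group, over a field $\kappa$ of characteristic zero, that becomes $GL_d$ over $\overline\kappa$. Then the trivial representation lies on a unique irreducible component $\R$ of $\Hom(\Pi,\U)$, and the restriction map
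$$
f\colon\R\to\Hom(G,\U)=\U^n
$$
is dominant and generically finite of odd degree.
\end{thm}

\begin{proof}
Let $\mathfrak u$ be the Lie algebra of $\U$, with trivial $\Pi$-action. At the trivial representation $1$, the scheme $\Hom(\Pi,\U)$ has tangent space $H^1(\Pi;\mathfrak u)\cong H^1(G;\mathfrak u)$. The obstructions to lifting infinitesimal deformations lie in $H^2(\Pi;\mathfrak u)=0$. So the scheme is smooth at $1$, and $f$ is \'etale there. Hence $\R$ is unique and geometrically irreducible, and $f$ is dominant and generically finite. Its degree is unchanged by extension of the ground field, so it depends only on $d$ and not on $\kappa$ or $\U$. We may therefore take $\kappa=\mathbb R$ and $\U=U(d)$.

The set $X$ of real points of $\R$ is then a compact real algebraic set of dimension $e=nd^2$. By a theorem of Borel and Haefliger, the sum of the $e$-simplices in any semialgebraic triangulation of $X$ is a cycle modulo $2$ \cite{BH}, \cite[Chapter 11]{BCR}. So $f\colon X\to U(d)^n$ has a degree modulo $2$. It counts the real points in a generic real fiber. The other complex points of that fiber occur in conjugate pairs. Thus it suffices to show that the degree modulo $2$ is $1$.

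Let $A=\Z_2^{d+1}$ act on $U(d)$, the first $d$ factors through conjugation by diagonal matrices with entries $\pm1$, and the last by complex conjugation. These are automorphisms of the real algebraic group. So $A$ acts on $X$, and $f$ is equivariant. Write $f^{-1}(1)=\{1\}\sqcup C$. The set $C$ is compact because $f$ is a local homeomorphism at $1$. A fixed point in $f^{-1}(1)$ is a homomorphism $\Pi\to\{\pm1\}^d$ that is trivial on $G$. It is trivial, since the cokernel in the hypothesis has odd order. Hence $A$ has no fixed point in $C$.

We now apply the usual localization argument in equivariant cohomology with $\Ft$ coefficients. Choose an $A$-invariant semialgebraic triangulation. The fundamental cycle is then invariant, and evaluation on it gives an $H^*(A)$-linear map
$$
\textstyle\int\colon H^*_A(X)\to H^{*-e}(A).
$$
Let $\theta\in H^e_A(U(d)^n,U(d)^n-\{1\})$ be the equivariant Thom class. The degree modulo $2$ is $\int f^*\theta$. By excision $f^*\theta=\theta_1+\theta_C$, where $\theta_1$ is supported at $1$ and $\theta_C\in H^e_A(X,X-C)$. Since $f$ is a local homeomorphism at $1$, we have $\int\theta_1=1$.

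Let $\omega$ be the product of the non-zero elements of $H^1(A)$. It restricts to zero on every proper subgroup of $A$. The set $C$ is covered by finitely many invariant open sets, each of which maps equivariantly to an orbit $A/A'$ with $A'\neq A$. So $\omega$ is nilpotent on a neighborhood of $C$, and a power of $\omega$ annihilates $\theta_C$. Since $H^*(A)$ is a polynomial ring, $\int\theta_C=0$. This completes the proof.
\end{proof}

\section{The Witt Classes of a Slice Link}\label{sec:slice}

Slice disks will allow us to realize $H_V(u)$ on a closed manifold. The twisted Witt class of a closed manifold need not be zero. However, by Proposition~\ref{prop:witt}(4) it does not change when the coefficients are twisted by a character. We record this property in all iterated double covers at once.

Call a subgroup $G\subset F$ \emph{dyadic} if it is joined to $F$ by a finite chain of subgroups, each of index two in the next. We allow $G=F$. If $\rho\colon G\to U(E)$ is a representation, then $\Ind\rho$ is a unitary representation of $F$ on the orthogonal sum of $[F:G]$ copies of $E$.

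\begin{defn}\label{defn:stationary}
A rational Seifert form $V$ is \textbf{stationary} if each $\lambda|V_i$ is metabolic and the following holds. Let $G$ be dyadic, $E$ a coefficient module over $\E$, $\rho\colon G\to U(E)$ and $\xi\colon G\to\Z$ homomorphisms, and $t$ a central element of $\E$ with $t\bar t=1$. Then
$$
[H_V(\Ind\rho)]=[H_V(\Ind(t^\xi\rho))]
$$
whenever both forms are defined and nonsingular.
\end{defn}

\begin{thm}\label{thm:stationary}
Suppose $L$ is slice and $\Sigma$ is a Seifert system for $L$. Then any anisotropic part of $V=H_q(\Sigma;\Q)$ is stationary.
\end{thm}

\begin{proof}
Let $W$ be the exterior of the slice disks. Then $\partial W=M$, the map $H_1(M)\to H_1(W)$ is an isomorphism, and $W$ has the homology of a wedge of circles. The class dual to $\Sigma_i$ extends over $W$. By transversality, $\Sigma_i$ bounds a compact oriented manifold $D_i$. So $\lambda|V_i$ is metabolic, and this property passes to an anisotropic part.

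Let $Y=N\cup_MW$. Its boundary is $\bigsqcup\Sigma_i\times S^1$. Let $\widehat Y$ be the closed manifold obtained by attaching copies of the $D_i\times S^1$. The group $\pi_1(\Sigma_i)$ maps trivially to $\pi_1(N)$, so every local system on $Y$ extends to $\widehat Y$. By duality,
\begin{equation}\label{eq:acyclic}
H_j(Y,N;\Z)\cong H^{2q+2-j}(W;\Z)=0\qquad(j\leq 2q).
\end{equation}

Fix $G,E,\rho_0,\xi,t_0$ as in Definition~\ref{defn:stationary}. Let $N_G$ be the cover of $N$ corresponding to $G$. It extends to a cover $Y_G$ of $Y$ with $H_j(Y_G,N_G;\Ft)=0$ for $j\leq 2q$. This follows from \eqref{eq:acyclic} one double cover at a time: the vanishing in degrees at most $2$ extends the next cover, and the transfer sequence preserves the vanishing. Hence $H_j(Y_G,N_G;\Z)$ is finite of odd order for $j\leq2q$.

Let $\Pi=\pi_1(Y_G)$. The map $H_2(N_G;\Q)\to H_2(\Pi;\Q)$ is onto, and it factors through $H_2(G;\Q)=0$. Thus $G\to\Pi$ satisfies the hypotheses of Theorem~\ref{thm:odd}. Let $K$ and $K'$ be the function fields of $\Hom(G,\U)$ and of $\R$. The tautological representation $\rho\colon G\to\U(K)$ extends to $\rho'\colon\Pi\to\U(K')$, and $[K':K]$ is odd. Also, for some odd integer $o$, the homomorphism $o\xi$ extends to $\xi'\colon\Pi\to\Z$. Let $t_1$ be a variable with $\bar t_1=t_1^{-1}$, and put $t=t_1^o$. Inducing $\rho'$ and $t_1^{\xi'}\rho'$ from $\Pi$ to $\pi_1(Y)$ gives two local systems on $\widehat Y$. Their restrictions to $N$ are $\Ind\rho$ and $\Ind(t^\xi\rho)$.

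We claim that for each of these local systems, with restriction $u$ to $N$:
\begin{enumerate}
\item[(a)] every $1-u_i$ is invertible;
\item[(b)] $H_V(u)$ is nonsingular;
\item[(c)] the twisted homology of $(Y,N)$ vanishes in degrees at most $2q$.
\end{enumerate}
Ranks of matrices can only drop under specialization, so it suffices to check each claim at one special point. For (a), take $t_1=1$ and let $\rho$ be the restriction of the scalar representation $x_i\mapsto2$ over $\overline\kappa$. For (b) and (c), take $t_1=1$ and the trivial representation, which lies on $\R$. Then (c) follows from the vanishing of $H_j(Y_G,N_G;\Q)$. For (b), multiply \eqref{eq:H} on the right by $\frac12\sum p_i\otimes(1-u_i)$ before specializing. This gives
$$
1+\sum_i \tfrac12(a-1)p_i\otimes(1-u_i).
$$
The operator $\frac12(a-1)$ is integral, since $\lambda(x,\frac12(a-1)x')=A^+(x,x')$. At the special point, $u$ is a sum of permutation representations of a finite $2$-group. The augmentation ideal of such a group is nilpotent modulo $2$. So the displayed matrix has odd determinant, which proves (b).

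By (a), the twisted homology of $(\widehat Y,Y)$ vanishes. By (c), and since $q+1\leq2q$, the map from the middle homology of $N$ to that of $\widehat Y$ is onto. It preserves intersection forms, so by (b) and Lemma~\ref{lem:calc} it is an isomorphism. Now Proposition~\ref{prop:witt}(4) gives
$$
[H_V(\Ind\rho)]=[H_V(\Ind(t^\xi\rho))]
$$
over $(\E\otimes_\kappa K')(t_1)$. This algebra is obtained from $(\E\otimes_\kappa K)(t)$ by an odd degree extension of the fixed field of the center. By Proposition~\ref{prop:witt}(2), the equality holds over $(\E\otimes_\kappa K)(t)$. It then holds with $V$ replaced by an anisotropic part.

It remains to specialize. Let $g_1,\dots,g_n$ be a basis of $G$, and let $\delta\neq0$ be a central element with $\bar\delta=-\delta$. The generic point may be written as
$$
\rho(g_l)=\rho_0(g_l)(1+\zeta_l)(1-\zeta_l)^{-1},\qquad t=t_0(1+\delta s)(1-\delta s)^{-1},
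$$
where the $\zeta_l$ are generic skew-adjoint operators and $s=\bar s$ is a variable. Apply Proposition~\ref{prop:witt}(3) at $\zeta_l=0$, $s=0$.
\end{proof}

The proof of the main theorem is now reduced to showing that an anisotropic stationary Seifert form is zero.

\section{From Witt Classes to Determinants}\label{sec:pencils}

In this section we show that the Witt classes of an anisotropic form determine its underlying module. The first step is a hermitian version of Higman's linearization trick. For a related result, in which a linear pencil is recovered from its singular locus, see \cite{KV}.

Let $k$ be a field of characteristic zero with a non-trivial involution. Here the center of each coefficient algebra is required to contain $k$, as a field with involution. A \emph{pencil} $P$ is a finite-dimensional $k$-vector space $V$ with a nonsingular hermitian form $\psi$ and self-adjoint operators $b_1,\dots,b_m$. Given self-adjoint operators $z_i$ on a coefficient module $E$, let $P(z)$ be the form on $V\otimes_kE$ represented by $1+\sum b_i\otimes z_i$. Call $P$ \emph{constant} if $[P(z)]=[P(0)]$ for all $E$ and all $z$ for which $P(z)$ is nonsingular. By Proposition~\ref{prop:witt}(3), it suffices to check this for generic $z$. Hence an anisotropic part of a constant pencil is constant.

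\begin{lem}\label{lem:constant}
If $P$ is constant and anisotropic, then every $b_i$ is zero.
\end{lem}

\begin{proof}
Let $\B_+$ be the span of the non-empty words in the $b_i$. It is an ideal in a semisimple algebra, so $\B_+=\B_+^2$.

We first claim that if $p\in\B_+\otimes_k\E$ is self-adjoint and $1+p$ is invertible, then $1+p$ and $1$ represent Witt equivalent forms on $V\otimes_k\E$. Write $p/2$ as a sum of terms $b_{i_1}\cdots b_{i_l}\otimes c$ with $l\geq2$. Such a term equals $-\beta(1+\nu)^{-1}\alpha$, where
$$
\beta=(-b_{i_1}\otimes c,0,\dots,0),\qquad \alpha=(0,\dots,0,b_{i_l}\otimes1)^T,
$$
and $\nu$ is the square matrix of size $l-1$ with $-b_{i_2}\otimes1,\dots,-b_{i_{l-1}}\otimes1$ just above the diagonal and zeros elsewhere. Taking block sums, we write $p/2$ itself in this way. The matrix
$$
\begin{pmatrix}1&\beta&\alpha^*\\ \beta^*&0&1+\nu^*\\ \alpha&1+\nu&0\end{pmatrix}
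$$
is affine-linear in the $b_i$. It is therefore the matrix of a form $P(z)$, where $E$ is the orthogonal sum of $\E$ and a hyperbolic module. Its lower right $2\times2$ block is nonsingular and metabolic, and the Schur complement of that block is $1+p$. The claim follows.

Suppose that $\B_+\neq0$, and let $\B$ be one of its simple factors. Then $\E_0=\B^{op}$ is a coefficient algebra. Let $\Tr\colon\B\to k$ be the trace of the regular representation, and let $\{\gamma_j\}$ and $\{\gamma^j\}$ be dual bases for $\Tr(xy)$. Then
$$
\sum_j\gamma^j\gamma_j=1,\qquad \sum_j\gamma_j\otimes x\gamma^j=\sum_j\gamma_jx\otimes\gamma^j\quad(x\in\B).
$$
The element $e=\sum\gamma_j\otimes\gamma^j\in\B\otimes_k\E_0$ does not depend on the bases, so it is self-adjoint. For $v\in\B V$ put $\iota(v)=\sum\gamma_jv\otimes\gamma^j$. The identities above show that $e(v\otimes x)=\iota(xv)$, that $e$ is idempotent, and that $\iota$ is an isomorphism from the left $\B$-module $\B V$ onto the right $\E_0$-module $Q=e(V\otimes\E_0)$. Moreover
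$$
\Tr\langle\iota v,\iota v'\rangle=\Tr\langle v\otimes1,\iota v'\rangle=\sum_j\psi(v,\gamma_jv')\Tr(\gamma^j)=\psi(v,v').
$$
Since $P$ is anisotropic, it follows that $Q$ is a non-zero hermitian module with no non-zero isotropic vector.

Now let $\E=\E_0(s)$, where $s=\bar s$ is a variable, and apply the claim to $p=(s-1)e$. We find that $Q\perp(-s)Q$ is metabolic over $\E$. So there are $v,v'\in Q[s]$, not both zero, with $\langle v,v\rangle=s\langle v',v'\rangle$. But a non-zero $v\in Q[s]$ has $\langle v,v\rangle$ non-zero and of even degree in $s$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:det}
Let $P=(V,\psi,b_i)$ and $P'=(V',\psi',b_i')$ be pencils such that $P\perp-P'$ is constant. Suppose that $P$ is anisotropic, that $\bigcap\ker b_i=0$, and that $\dim\bigl(V'/\bigcap\ker b_i'\bigr)\leq\dim V$. Then
$$
\det\Bigl(1+\sum b_i\otimes z_i\Bigr)=\det\Bigl(1+\sum b_i'\otimes z_i\Bigr)
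$$
for all square matrices $z_i$ of a common size over any extension field of $k$.
\end{lem}

\begin{proof}
Call a composition factor \emph{trivial} if all the operators vanish on it. Let $P''$, with underlying space $V''$, be obtained from an anisotropic part of $P'$ by discarding its trivial summand. Then $P\perp-P''$ is constant and has no trivial composition factor. By Lemma~\ref{lem:constant} its anisotropic part is zero. So it has an invariant isotropic subspace of half the dimension. This subspace meets both summands trivially, so it is the graph of a module isomorphism $V\cong V''$. Thus $V$ is a subquotient of $V'$. By the dimension hypothesis, all the remaining composition factors of $V'$ are trivial, and they contribute $1$ to the determinant.
\end{proof}

We apply this to Seifert forms. Let $\tau$ be a variable and set
$$
t=\frac{1-\tau}{1+\tau},\qquad y^\tau=(y+\tau)(1+\tau y)^{-1}=\tau^{-1}+(1-\tau^{-2})(y+\tau^{-1})^{-1}.
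$$
If $y=(1+u)(1-u)^{-1}$, then $y^\tau=(1+tu)(1-tu)^{-1}$. From now on we often omit tensor signs.

\begin{prop}\label{prop:identity}
Let $V$ be an anisotropic stationary Seifert form. There is a non-zero scalar $c$ such that, for every $d$ and for generic $d\times d$ matrices $y_i$,
$$
\det(1+\tau y_1)^{\dim V_1}\det\Bigl(a+p_1y_1^\tau+\sum_{j\geq2}p_jy_j\Bigr)=c^d\det\Bigl(a+\sum_{i\geq1}p_iy_i\Bigr).
$$
\end{prop}

\begin{proof}
Let $k=\Q(\sigma,\tau)$, with $\bar\sigma=-\sigma$ and $\bar\tau=-\tau$. Let $H(y)$ be the form given by \eqref{eq:H}, as a function of skew-adjoint operators $y_i$. Let $H'(y)$ be the form on $(V\perp V_1)\otimes E$ represented by the skew-adjoint operator
$$
\begin{pmatrix}
a+\tau^{-1}p_1+\sum_{j\geq2}p_jy_j&\text{inclusion}\\
-p_1&(1-\tau^{-2})^{-1}(y_1+\tau^{-1})
\end{pmatrix}.
$$
For generic $y$ the lower right block is nonsingular. It is metabolic because $\lambda|V_1$ is. Its Schur complement is $H(y_1^\tau,y_2,\dots,y_m)$. Apply Definition~\ref{defn:stationary} with $G=F$ and $\xi$ the exponent sum of $x_1$. This gives $[H'(y)]=[H(y)]$ for generic $y$.

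Both forms are nonsingular when every $y_i=\sigma$; for $H'$, put $\tau=0$ in the Schur complement.Substitute $y_i=\sigma(1+z_i)$, and multiply both forms by $\sigma$ if they are skew-hermitian. Then $H$ and $H'$ become pencils $P$ and $P'$. By Proposition~\ref{prop:witt}(3), $P\perp-P'$ is constant. The operators of $P'$ vanish on $V_1\oplus0$, which has codimension $\dim V$. The operators of $P$ are $b_i=\sigma(a+\sigma)^{-1}p_i$. Their sum is invertible, and they generate the same $k$-algebra as $a$ and the $p_i$. So an invariant isotropic subspace for $P$ is invariant and isotropic for $(V\otimes k,\lambda)$. Specializing it at $\sigma=0$ and then at $\tau=0$, as in Proposition~\ref{prop:witt}(3), gives one of the same dimension in $V$. Hence $P$ is anisotropic.

Lemma~\ref{lem:det} now applies. Computing the determinant of $H'$ from its Schur complement gives the stated identity.
\end{proof}

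\section{Cyclic Covers and the Proof of the Main Theorem}\label{sec:covers}

A non-zero Seifert form may well be insensitive to the characters of $F$. This happens for Bing doubles, where the knot is tied along a commutator. Covering links deal with that case \cite{CLR}. We will show that every anisotropic stationary form behaves in the same way: it breaks up into smaller pieces in a cyclic cover. The induction is similar to that of Magnus for one-relator groups. For $V\neq0$, let $\ell(V)$ be the least dimension of a non-zero invariant subspace.

\begin{thm}\label{thm:descent}
If $V$ is a non-zero anisotropic stationary Seifert form, then there is another such form $\widetilde V$, possibly with a different number of components, with $\ell(\widetilde V)<\ell(V)$.
\end{thm}

We prepare for the proof with three lemmas. Fix an invariant subspace $S$ of dimension $\ell(V)$, and renumber so that $p_1S\neq0$. Put $p'=1-p_1$ and $V'=p'V$. With respect to $V=V_1\oplus V'$, write
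$$
a=\begin{pmatrix}a_{11}&a_{12}\\a_{21}&a_{22}\end{pmatrix}.
$$
For a matrix $u$, with $y=(1+u)(1-u)^{-1}$, consider the Schur complement
$$
b(u)=a_{22}-a_{21}(a_{11}+y)^{-1}a_{12}.
$$

\begin{lem}\label{lem:trace}
Every eigenvalue of $a_{11}$ is $\pm1$. Consequently $b(u)=\sum_nb_n\otimes u^n$ is a Laurent polynomial, with $b_n\in\operatorname{End}(V')$ and $b_n^*=-b_{-n}$. Moreover, for indices $j_1,\dots,j_l\geq2$,
$$
\tr(b_{n_1}p_{j_1}\cdots b_{n_l}p_{j_l})=0\quad\text{if } n_1+\dots+n_l\neq0 .
$$
\end{lem}

\begin{proof}
Put $w_j=y_j^{-1}$ and $w=\sum_{j\geq2}p_j\otimes w_j$. Multiply the identity of Proposition~\ref{prop:identity} by $\det w$ and take Schur complements. Writing $y$ for $y_1$, we get
\begin{multline}\label{eq:schur}
\det(1+\tau y)^{\dim V_1}\det(a_{11}+y^\tau)\det(1+b(tu)w)\\=c^d\det(a_{11}+y)\det(1+b(u)w).
\end{multline}
This is polynomial in the $w_j$, so it holds for all $w_j$. Take $w=0$ and $d=1$, and compare the roots in $y$. For each eigenvalue $\alpha$ of $a_{11}$, we find that $(\alpha+\tau)/(1+\alpha\tau)$ is again an eigenvalue. It is therefore independent of $\tau$, so $\alpha=\pm1$.

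We have $(y+1)^{-1}=\frac12(1-u)$ and $(y-1)^{-1}=\frac12(u^{-1}-1)$. So $(a_{11}+y)^{-1}$, and hence $b(u)$, is a Laurent polynomial in $u$. For scalar $u$, the skew-adjointness of $a$ gives $b(u)^*=-b(u^{-1})$. Thus $b_n^*=-b_{-n}$.

Dividing \eqref{eq:schur} by its value at $w=0$ gives $\det(1+b(tu)w)=\det(1+b(u)w)$, for all $w_j$ and all invertible $u$. Since $w$ may be rescaled, it follows that
\begin{equation}\label{eq:tr}
\tr\,(b(tu)w)^l=\tr\,(b(u)w)^l .
\end{equation}
We choose matrices that isolate the given word. Let $r$ be large, and take a basis $\epsilon_{\nu,f}$ with $\nu\in\Z_l$ and $f\in\Z_r$. Let $u\epsilon_{\nu,f}=\epsilon_{\nu,f+1}$. Let $e_\nu$ be the matrix unit that sends $\epsilon_{\nu+1,n_{\nu+1}}$ to $\epsilon_{\nu,0}$, and let $w_j$ be the sum of the $e_\nu$ with $j_\nu=j$. Then $e_\nu u^ne_{\nu'}=0$ unless $\nu'=\nu+1$ and $n\equiv n_{\nu+1}$ modulo $r$. So only the $l$ cyclic rotations of the given word contribute, and the left-hand side of \eqref{eq:tr} is
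$$
l\,t^{n_1+\dots+n_l}\tr(b_{n_1}p_{j_1}\cdots b_{n_l}p_{j_l}).
$$
The right-hand side is independent of $t$, and the result follows.
\end{proof}

Let $\B'\subset\operatorname{End}(V')$ be the algebra generated by the $b_n$ and the $p_j$, $j\geq2$.

\begin{lem}\label{lem:corner}
$V'$ is anisotropic with respect to $\B'$. It has a non-zero $\B'$-submodule of dimension less than $\ell(V)$.
\end{lem}

\begin{proof}
Let $\B$ be the algebra generated by $a$ and all the $p_i$. Expanding $b(u)$ in powers of $y^{-1}$ shows that the $b_n$ have the same span as $a_{22}$ together with the $a_{21}a_{11}^ia_{12}$, $i\geq0$. Hence $\B'=p'\B p'$. If $U\subset V'$ is $\B'$-invariant and isotropic, then $\B U$ is isotropic, because
$$
\lambda(\beta v,\beta'v')=\lambda(v,p'\beta^*\beta'p'v')\qquad(v,v'\in U;\ \beta,\beta'\in\B).
$$
So $U=0$.

The subspace $p'S$ is a $\B'$-submodule, and $\dim p'S<\dim S$. Suppose it were zero. Then $S\subset V_1$, and by Lemma~\ref{lem:trace} it would contain an eigenvector of $a$ with eigenvalue $\pm1$. Since $a$ is skew-adjoint, this vector would span an invariant isotropic line. This is a contradiction.
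\end{proof}

\begin{lem}\label{lem:grading}
There is an orthogonal grading $V'=\bigoplus_{n\geq0}V'[n]$ whose projections $\Pi_n$ lie in $\B'$. With respect to it, $b_n$ has degree $n$ and each $p_j$ has degree $0$. Every non-zero $\B'$-submodule meets $V'[0]$ non-trivially.
\end{lem}

\begin{proof}
Give $b_n$ degree $n$ and $p_j$ degree $0$. Let $\B'_n$ be the span of the words of degree $n$. By Lemma~\ref{lem:trace}, $\B'_n$ and $\B'_{n'}$ are orthogonal under $\tr(xy)$ unless $n+n'=0$. This pairing is nonsingular, since $\B'$ is semisimple and the characteristic is zero. Hence the sum $\B'=\sum\B'_n$ is direct.

The derivation that multiplies $\B'_n$ by $n$ is inner, again by semisimplicity. Write it as $[\eta,-]$, where $\eta\in\B'$ is the unique choice that is orthogonal to the center. Taking adjoints reverses degrees, so $\eta^*=\eta$ by uniqueness. In each matrix factor of $\B'\otimes\overline\Q$, the element $\eta$ is diagonalizable, has trace zero, and has eigenvalues that differ by integers. These eigenvalues are therefore rational, and they are the same in Galois conjugate factors. In each simple factor of $\B'$, subtract from $\eta$ its least eigenvalue. The result is still self-adjoint, and its eigenspaces give the required grading.
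\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $n_0$ be the largest degree that occurs in $V'$, and let $r>2n_0$ be a power of $2$. We define a Seifert form $\widetilde V$ whose components are indexed by the pairs $(j,e)$ with $2\leq j\leq m$ and $e\in\Z_r$. It is the orthogonal sum of $r$ copies $V^f$ of $V'$, one for each $f\in\Z_r$. On $V^f$ we set
$$
\tilde a=\sum_nb_n,\qquad \tilde p_{j,f+n}=p_j\Pi_n\quad(0\leq n<r).
$$

First we show that $\widetilde V$ is anisotropic and that $\ell(\widetilde V)<\ell(V)$. Since $b_n=\sum_i\Pi_{i+n}\tilde a\Pi_i$, the invariant subspaces of $V^f$ are exactly the $\B'$-submodules of $V'$. By Lemma~\ref{lem:corner}, each $V^f$ is non-zero and anisotropic, and $\ell(\widetilde V)<\ell(V)$.

For a simple submodule of $V^f$, consider the set of $e$ such that some $\tilde p_{j,e}$ is non-zero on it. By Lemma~\ref{lem:grading}, this set contains $f$ and lies in $\{f,\dots,f+n_0\}$. Since $r>2n_0$, it determines $f$. So distinct $V^f$ have no composition factor in common. Every invariant subspace of $\widetilde V$ is therefore the sum of its intersections with the $V^f$, and $\widetilde V$ is anisotropic.

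It remains to show that $\widetilde V$ is stationary. Its $(j,e)$ component is isometric to $V_j$, so it is metabolic. Let $F_r\subset F$ be the subgroup on which the exponent sum of $x_1$ is divisible by $r$. It is dyadic, and it is free on $x_1^r$ and the elements $x_{j,e}=x_1^{-e}x_jx_1^e$, $0\leq e<r$. Let $\widetilde F$ be the free group on the $x_{j,e}$, and let $\varphi\colon F_r\to\widetilde F$ be the projection that kills $x_1^r$. Let $\chi$ be the character of $F_r$ with $\chi(x_1^r)=-1$ and $\chi(x_{j,e})=1$.

Suppose $\tilde u\colon\widetilde F\to U(E)$ is such that $H_{\widetilde V}(\tilde u)$ is defined and nonsingular. Let
$$
u=\Ind_{F_r}^F\bigl(\chi\cdot(\tilde u\circ\varphi)\bigr),\qquad\text{acting on }\bigoplus_{f=0}^{r-1}x_1^f\otimes E .
$$
We claim that $H_V(u)$ is defined and nonsingular, and that
\begin{equation}\label{eq:cover}
[H_V(u)]=[H_{\widetilde V}(\tilde u)].
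\end{equation}
We have $u_1^r=-1$. For $j\geq2$, the operator $u_1^{-n}u_ju_1^n$ acts on $x_1^f\otimes E$ as $\tilde u_{j,f+n}$, where the index is read modulo $r$. So every $1-u_i$ is invertible.

By Lemma~\ref{lem:trace} the block $a_{11}+y_1$ of $H_V(u)$ is nonsingular. It is metabolic, since the generalized eigenspaces of $a_{11}$ for $1$ and $-1$ are complementary and isotropic. Its Schur complement is
$$
\sum_nb_n\otimes u_1^n+\sum_{j\geq2}p_j\otimes y_j .
$$
Conjugation by the isometry $\sum_n\Pi_n\otimes u_1^n$ transforms this into
$$
\sum_nb_n\otimes1+\sum_{j,n}p_j\Pi_n\otimes u_1^{-n}y_ju_1^n .
$$
On $V'\otimes(x_1^f\otimes E)$, the last operator is the one that defines $H_{V^f}(\tilde u)$. This proves the claim.

Finally, suppose that $\tilde u=\Ind_{\widetilde G}^{\widetilde F}(t^\xi\rho)$, with $\widetilde G$ dyadic and $\rho,\xi,t$ as in Definition~\ref{defn:stationary}. Then $G=\varphi^{-1}(\widetilde G)$ is dyadic in $F$, and
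$$
u\cong\Ind_G^F\bigl(t^{\xi\circ\varphi}\cdot\chi\cdot(\rho\circ\varphi)\bigr).
$$
The same holds with $1$ in place of $t$. Since $V$ is stationary, \eqref{eq:cover} shows that $\widetilde V$ is stationary. This completes the proof of Theorem~\ref{thm:descent}.
\end{proof}

We can now prove the results stated in Section~\ref{sec:intro}.

\begin{thm}\label{thm:main}
Let $L\subset S^{2q+1}$, $q\geq 1$, be a boundary link, or more generally a homology boundary link. If $L$ is slice then every Seifert form for $L$ is metabolic.
\end{thm}

\begin{proof}
Let $\Sigma$ be a Seifert system for $L$. By Theorem~\ref{thm:stationary}, an anisotropic part of $H_q(\Sigma;\Q)$ is stationary. If it were non-zero, Theorem~\ref{thm:descent} would give an infinite decreasing sequence of positive integers. So $H_q(\Sigma;\Q)$ has an invariant subspace $U$ with $U=U^\perp$, and the Seifert form is metabolic.
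\end{proof}

\begin{cor}\label{cor:high}
For a boundary link $L\subset S^{2q+1}$, $q\geq 2$, the following are equivalent: $L$ is slice; $L$ is boundary slice; the Seifert form of $L$ is metabolic.
\end{cor}

\begin{proof}
A boundary slice link is slice. A slice boundary link has a metabolic Seifert form by Theorem~\ref{thm:main}. For $q\geq2$, a boundary link with a metabolic Seifert form is boundary slice \cite{Ko,Mi}.
\end{proof}

\begin{cor}\label{cor:string}
The Seifert form defines an epimorphism $\B(m)\to G(m,-1)$.
\end{cor}

\begin{proof}
Stacking boundary string links adds their Seifert forms, and passing to the concordance inverse negates the class in $G(m,-1)$. If $\beta_0$ and $\beta_1$ are concordant, then the closure of $\beta_0\beta_1^{-1}$ is a slice boundary link. By Theorem~\ref{thm:main}, $\beta_0$ and $\beta_1$ have the same class. So the homomorphism is well defined. It is onto because every Seifert form is realized by a boundary link \cite{Ko}, and every boundary link is the closure of a boundary string link with the same Seifert form.
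\end{proof}

\end{document}
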